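\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The Fefferman--Stein inequality in two parameters]{The Fefferman--Stein inequality for the strong maximal function in two parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-parameter strong maximal operator $\cM$ maps $L^p(\cM w)$ to $L^p(w)$ for every weight $w$ and every $p>1$. This was previously known under an $A_\infty$ hypothesis on $w$. We also obtain the sharp $L\log^2L$ endpoint estimate and the sharp order of the constant as $p\to1$, and we deduce a pointwise bound by a positive dyadic shift.
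\end{abstract}

\maketitle

\section{Introduction}

This article concerns estimates with arbitrary weights for the strong maximal operator
\[
	\cM f(z)=\sup_{R\ni z}\av{|f|}_R,\qquad z\in\R^{d_1}\times\R^{d_2}.
\]
Here $\av{g}_R=\frac1{|R|}\int_Rg$, and $R$ runs over the products of two cubes with sides parallel to the axes. For $d_1=d_2=1$ these are all the axis-parallel rectangles of the plane. A weight is any nonnegative locally integrable function.

For the Hardy--Littlewood maximal operator $M$, Fefferman and Stein \cite{FS} proved that
\begin{equation}\label{FS1}
	\int (Mf)^pw\le C_p\int|f|^p\,Mw,\qquad 1<p<\infty,
\end{equation}
for every weight $w$, together with a weak-type version at $p=1$. This result is the model for the weighted endpoint theory of the positive dyadic shifts
\[
	\mathcal{A}f=\sum_Q\alpha_Q\av f_Q\one_Q,
\]
where $\{\alpha_Q\}$ is a Carleson sequence, and of the singular integrals that they dominate. The exact unweighted weak-type bound for $\mathcal A$ was found by Rey and Reznikov \cite{RR}. With a general weight, $Mw$ has to be enlarged; see \cite{RT} and \cite{DLR}.

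In two parameters even the model inequality has been an open problem. Applying \eqref{FS1} in each variable gives a bound in which the weight is replaced by an iterated maximal function, and this can be arbitrarily larger than $\cM w$. We show that $\cM w$ is enough.

\begin{theorem}\label{MainTheorem}
There is a constant $C=C(d_1,d_2)$ such that, for every weight $w$, every measurable $f$ and every $\lambda>0$,
\begin{equation}\label{endpoint}
	\int(\cM f-\lambda)_+\,w\le C\int_{\{|f|>\lambda/2\}}|f|\log^2\Bigl(e+\frac{|f|}\lambda\Bigr)\,\cM w .
\end{equation}
Consequently, for every $1<p<\infty$,
\begin{equation}\label{FS2}
	\int(\cM f)^pw\le C_p\int|f|^p\,\cM w,
\end{equation}
where $C_p$ depends only on $p,d_1,d_2$, and $C_p\le C(p-1)^{-2}$ for $p\le2$.
\end{theorem}

Neither the power of the logarithm nor the power of $p-1$ can be improved, even for $w=1$. If $[w]_{A_1}=\|\cM w/w\|_\infty$ is finite, then \eqref{FS2} gives
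\begin{equation}\label{A1}
	\|\cM\|_{L^p(w)\to L^p(w)}\le C_p^{1/p}\,[w]_{A_1}^{1/p}.
\end{equation}
The exponent $1/p$ is sharp, whereas iteration gives $2/p$.

We record two more consequences, both in the plane. The first bounds the maximal function pointwise by a positive dyadic shift. Let $\cM_N$ be the maximal operator over the dyadic rectangles in $[0,1)^2$ with both sides at least $2^{-N}$.

\begin{corollary}\label{Shift}
Let $1<p<\infty$, let $f\ge0$ be constant on the dyadic squares of side $2^{-N}$, and put $d\mu=f^p\,dz$. There are numbers $\alpha_R\ge0$, indexed by these rectangles, such that
\[
	(\cM_Nf)^p\le C_p\sum_R\alpha_R\av{f^p}_R\one_R
	\qquad\text{and}\qquad
	\sum_{R\subseteq\Omega}\alpha_R\,\mu(R)\le\mu(\Omega)
\]
for every union of rectangles $\Omega$. The constant depends only on $p$.
\end{corollary}

The second is the two-parameter form of the inequalities of Chang, Wilson and Wolff \cite{CWW} and of Chanillo and Wheeden \cite{CW}. Let $h_R$ be the $L^2$-normalized product Haar functions, and let $Sf=(\sum_R|(f,h_R)|^2\one_R/|R|)^{1/2}$.

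\begin{corollary}\label{Square}
For $1<p\le2$ and every weight $w$ on $\R^2$,
\[
	\int(Sf)^pw\le C_p\int|f|^p\,\cM w.
\]
\end{corollary}

Inequality \eqref{FS2} was proved for weights in the strong $A_\infty$ class by Lin \cite{Lin} in the plane and by P\'erez \cite{Perez} in general. For the same class, the weak-type $L\log L$ estimate is due to Mitsis \cite{Mitsis}, and its version in any number of parameters to Luque and Parissis \cite{LP}. The $A_\infty$ condition lets one pass to the almost disjoint subfamily of rectangles selected in \cite{CF}. For arbitrary weights, Saito and Tanaka \cite{ST} obtained the planar estimates with $\cM(Mw)$ in place of $\cM w$. To our knowledge, \eqref{FS2} for arbitrary weights was not known for any finite $p$.

The difficulty is that $\cM w$ only controls the mass of single rectangles, while the level sets of $\cM f$ are unions of rectangles. Carleson's example \cite{Carleson} shows that bounds of the first kind do not in general imply bounds of the second kind; see \cite{MPVZ} and \cite{PP} for a different setting in which they do. The usual sparse domination is also unavailable, by a theorem of Barron, Conde-Alonso, Ou and Rey \cite{BCOR}.

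Our proof treats the two variables differently. In the second variable we run a Bellman function argument, in the manner of \cite{NTV} and \cite{RR}, on a functional of pairs of functions of the first variable. Its main inequality holds only up to an error. We estimate the error using nothing but averages of $w$ over rectangles that meet the support of $f$. One step, Lemma \ref{Maximal}, is a maximal $L^p$ variant of the localized square function inequalities of Brossard \cite{Brossard} and Merryfield \cite{Merryfield}.

Section 2 sets up the functional and proves its main inequality, and Section 3 estimates the error. Together they settle the case in which $\cM w\le1$ on the support of $f$. Section 4 removes this restriction and proves the results above. Section 5 contains the examples which show sharpness, and says what remains open.

\section{The Bellman functional}

Fix $N\ge1$ and let $\cD$ be the family of dyadic subintervals of $[0,1)$ of length at least $2^{-N}$. We call the shortest ones \emph{leaves}. The two halves of $I$ are $I_\pm$, and its parent is $\widehat I$. Until the proof of Theorem \ref{MainTheorem}, all functions are constant on leaves, or on products of two leaves. From now on $M$ is the maximal operator over $\cD$, and $\cM_N$ is the one over $\cD\times\cD$. The notation $A\lesssim B$ means $A\le CB$ with an absolute constant $C$.

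In this section and the next, $1<p\le2$. We use two standard one-parameter estimates. The first is the dyadic form of \eqref{FS1},
\begin{equation}\label{Doob}
	\int(Mu)^pw\lesssim\frac1{p-1}\int|u|^p\,Mw,
\end{equation}
which for $w=1$ is Doob's inequality. The second is the Carleson embedding theorem: if $c_J\ge0$ and $\sum_{J\subseteq J_0}c_J|J|\le|J_0|$ for all $J_0\in\cD$, then
\begin{equation}\label{CET}
	\sum_Jc_J\av{|g|}_J^p|J|\lesssim\frac1{p-1}\int|g|^p .
\end{equation}

The core of the article is the following special case of \eqref{FS2}.

\begin{proposition}\label{OneLevel}
Let $f,w\ge0$ be functions on $[0,1)^2$ such that
\begin{equation}\label{light}
	\av w_R\le1\qquad\text{for every $R\in\cD\times\cD$ with }\av f_R>0 .
\end{equation}
Then
\[
	\int(\cM_Nf)^pw\lesssim\frac1{(p-1)^2}\int f^p .
\]
\end{proposition}

For nonnegative functions $u$ and $\nu$ on $[0,1)$ define
\[
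	\B(u,\nu)=\int_0^1(Mu)^p\,\nu .
\]
Let $I_u(x)$ be the largest interval containing $x$ on which the average of $u$ equals $Mu(x)$, and put
\[
	G_{u,v}(x)=(Mu(x))^{p-1}\av v_{I_u(x)} .
\]

\begin{lemma}[Main inequality]\label{MainInequality}
If $|v|\le u$, $|D|\le\nu$ and $a_\pm\ge0$, then
\[
	\frac12\sum_\pm\B(u\pm v,\ \nu\pm D+a_\pm)\ \ge\ \B(u,\nu)+\frac12\sum_\pm\B(u\pm v,a_\pm)+p\int G_{u,v}\,D .
\]
\end{lemma}

\begin{proof}
Since $\B$ is linear in its second argument, we may assume that $a_\pm=0$. Testing on $I_u(x)$ and using the convexity of $t^p$ gives
\[
	\bigl(M(u\pm v)\bigr)^p\ge\bigl(Mu\pm\av v_{I_u}\bigr)^p\ge(Mu)^p\pm p\,G_{u,v}.
\]
Multiply by $\nu\pm D\ge0$, average over the two signs and integrate.
\end{proof}

We now iterate this inequality in the second variable. Let $f$ and $w$ be as in Proposition \ref{OneLevel}. For $J\in\cD$ put $f^J(x)=\av{f(x,\cdot)}_J$, so that
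\[
	\cM_Nf(x,y)=\max_{J\ni y}Mf^J(x).
\]
Let $\tau(x,y)$ be the largest $J\ni y$ at which this maximum is attained, and define
\[
	a^J(x)=\av{(w\one_{\{\tau=J\}})(x,\cdot)}_J,\qquad
	\nu^J(x)=\av{(w\one_{\{\tau\supseteq J\}})(x,\cdot)}_J .
\]
Thus $a^J$ is the part of the weight at which $J$ is selected, and $\nu^J$ is the part at which $J$ or one of its ancestors is selected. We have
\begin{equation}\label{linearize}
	\int(\cM_Nf)^pw=\sum_{J}|J|\,\B(f^J,a^J).
\end{equation}
If $J$ is not a leaf, define $v^J$ and $D^J$ by
\[
	f^{J_\pm}=f^J\pm v^J,\qquad \av{(w\one_{\{\tau\supseteq J\}})(x,\cdot)}_{J_\pm}=\nu^J(x)\pm D^J(x).
\]
Then $|v^J|\le f^J$, $|D^J|\le\nu^J$, and
\begin{equation}\label{evolution}
	\nu^{J_\pm}=\nu^J\pm D^J+a^{J_\pm}.
\end{equation}
Apply Lemma \ref{MainInequality} at each $J$ which is not a leaf, multiply by $|J|$ and add. The sum telescopes. Since $\nu^{[0,1)}=a^{[0,1)}$, formula \eqref{linearize} gives
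\[
	\int(\cM_Nf)^pw\le\sum_{J\text{ leaf}}|J|\,\B(f^J,\nu^J)+p\,\mathcal E,
\]
where
\[
	\mathcal E=\sum_{J\text{ not a leaf}}|J|\,\Bigl|\int G_{f^J,v^J}\,D^J\Bigr| .
\]
If $J$ is a leaf and $y\in J$, then $f^J=f(\cdot,y)$ and $\nu^J=w(\cdot,y)$. By \eqref{light}, $M\nu^J\le1$ wherever $f^J>0$. So \eqref{Doob} bounds the sum over leaves by $C(p-1)^{-1}\int f^p$, and Proposition \ref{OneLevel} is reduced to the estimate
\begin{equation}\label{error}
	\mathcal E\lesssim\frac1{(p-1)^2}\int f^p .
\end{equation}

\section{Estimating the error term}

For a function $u$ of one variable we abbreviate $u_I=\av u_I$. On the cone $|t|\le s$ define
\[
	Q(s,t)=s^{p-2}t^2,\qquad Q(0,0)=0 .
\]
The function $Q^{1/p}=s\,|t/s|^{2/p}$ is convex on this cone, because $2/p\ge1$. The binomial series also gives
\[
	\tfrac12\bigl((s+t)^p+(s-t)^p\bigr)\ge s^p+\tfrac{p-1}2\,Q(s,t).
\]
For $u\ge0$ and $I$ not a leaf, put $q_I(u)=Q\bigl(u_I,\frac12(u_{I_+}-u_{I_-})\bigr)$. Summing the last inequality over the tree yields
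\begin{equation}\label{LP}
	\sum_Iq_I(u)|I|\lesssim\frac1{p-1}\int u^p .
\end{equation}
For $K\in\cD$ other than $[0,1)$, define
\[
	\rho_K(u)=\begin{cases}q_{\widehat K}(u)+u_K^p&\text{if $K$ is a leaf,}\\ q_{\widehat K}(u)&\text{otherwise.}\end{cases}
\]
Then $\rho_K^{1/p}$ is a convex function of $u\ge0$, and $\rho_K(u)=0$ when $u_{\widehat K}=0$. By \eqref{LP},
\begin{equation}\label{rhosum}
	\sum_K\rho_K(u)|K|\lesssim\frac1{p-1}\int u^p .
\end{equation}

Given $|v|\le u$ and a real function $D$, we consider the two maximal functions
\[
	V_{u,v}(x)=\max_{I\ni x}Q(u_I,v_I)^{1/2},\qquad
	Z_{u,D}(x)=\max_{K\ni x,\ K\ne[0,1)}u_{\widehat K}^{\,p/2}\,|D_K| .
\]
Their product controls the error in the main inequality.

\begin{lemma}\label{Pairing}
We have $\bigl|\int G_{u,v}\,D\bigr|\lesssim\int V_{u,v}\,Z_{u,D}$.
\end{lemma}

\begin{proof}
We may assume that $u$ does not vanish identically. For $I\in\cD$ let $X_I=\max_{I'\supseteq I}u_{I'}$, let $I^*\supseteq I$ be the largest interval at which this maximum is attained, and put $\gamma_I=X_I^{p-1}v_{I^*}$. On each leaf $I$ we have $G_{u,v}=\gamma_I$. For every $I\in\cD$,
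\begin{equation}\label{gamma}
	|\gamma_I|=X_I^{p/2}\,Q(u_{I^*},v_{I^*})^{1/2}\le X_I^{p/2}\,\min_IV_{u,v}.
\end{equation}

We define \emph{starting} and \emph{stopping} intervals alternately. The interval $[0,1)$ is starting. If $P$ is starting, its stopping intervals are the maximal $K\subseteq P$ such that $u_K<X_K/4$ or $K$ is a leaf. They partition $P$. If $K$ is stopping, its starting intervals are the maximal $P\subsetneq K$ such that $u_P\ge X_K/2$.

The starting intervals of $K$ cover at most half of $K$. Indeed, there are none if $K$ is a leaf, and otherwise $u_K<X_K/4$. Let $E_K$ be the part of $K$ that they leave uncovered. The sets $E_K$ are pairwise disjoint, they cover $[0,1)$, and $|E_K|\ge|K|/2$.

If $x\in E_K$, every interval $I\subsetneq K$ containing $x$ has $u_I<X_K/2$, and so $G_{u,v}(x)=\gamma_K$. Let $K^-$ be the stopping interval that precedes $K$ in the construction, with $\gamma_{K^-}=0$ if there is none. Then
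\begin{equation}\label{telescope}
	G_{u,v}=\sum_{K\text{ stopping}}(\gamma_K-\gamma_{K^-})\one_K .
\end{equation}

The interval $[0,1)$ is not stopping, and we claim that $X_K\le4u_{\widehat K}$ for every stopping $K$. Note that $u_K\le2u_{\widehat K}$. Let $P$ be the starting interval that produced $K$. If $K\ne P$, then $u_{\widehat K}\ge X_{\widehat K}/4$ by the maximality of $K$, and the claim follows from $X_K=\max(X_{\widehat K},u_K)$. If $K=P$, then the maximality of $P$ gives $X_K=\max(X_{K^-},u_K)\le2u_K\le4u_{\widehat K}$.

Since $X_{K^-}\le X_K$, the claim together with \eqref{gamma} and \eqref{telescope} gives
\[
	\Bigl|\int G_{u,v}\,D\Bigr|\lesssim\sum_{K\text{ stopping}}\bigl(\min_KV_{u,v}\bigr)\,u_{\widehat K}^{\,p/2}|D_K|\,|K|
	\le2\sum_{K\text{ stopping}}\int_{E_K}V_{u,v}\,Z_{u,D}. \qedhere
\]
\end{proof}

The intervals which realize the maximum in $Z_{u,D}$ will change with $J$, so we cannot sum in $J$ directly. We first bound $Z_{u,D}$ by a quadratic form in the averages of $D$, with coefficients that depend on $u$ in a convex way. This rests on a two-point inequality.

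\begin{lemma}\label{TwoPoint}
If $|t|\le s$ and $\theta,\delta\in\R$, then
\[
	\Bigl(\frac12\sum_\pm\bigl[(s\pm t)^p(\theta\pm\delta)^2\bigr]^{3/4}\Bigr)^{4/3}\ge\bigl(s^p-4Q(s,t)\bigr)\theta^2 .
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $s=1$. Define $a$ and $b$ by $(1\pm t)^{p/2}=a\pm b$. By concavity $0<a\le1$. Also $a^2-b^2=(1-t^2)^{p/2}\ge1-t^2$, and hence $b^2\le t^2$. Write
\[
	(a\pm b)(\theta\pm\delta)=\xi\pm\eta,\qquad\xi=a\theta+b\delta,\quad\eta=a\delta+b\theta .
\]
We use the classical inequality
\[
	\Bigl(\frac{|\xi+\eta|^r+|\xi-\eta|^r}2\Bigr)^{2/r}\ge\xi^2+(r-1)\eta^2,\qquad1\le r\le2
\]
(see \cite{BCL}) with $r=3/2$. It shows that the left side in the lemma is at least $\xi^2+\eta^2/2$. Since $(a^2-b^2)\theta=a\xi-b\eta$, the Cauchy--Schwarz inequality gives
\[
	(1-t^2)^2\theta^2\le(1+2t^2)\bigl(\xi^2+\eta^2/2\bigr).
\]
Finally, $(1-t^2)^2\ge(1+2t^2)(1-4t^2)$.
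\end{proof}

\begin{lemma}\label{Maximal}
We have $\int Z_{u,D}^2\lesssim\sum_K\rho_K(u)\,D_K^2\,|K|$.
\end{lemma}

\begin{proof}
Put
\[
	A_I=4\sum_{I'\supsetneq I}q_{I'}(u)D_{I'}^2,\qquad T_I=u_I^pD_I^2+A_I .
\]
Both halves of $I$ have $A_{I_\pm}=A_I+4q_I(u)D_I^2$. The reverse Minkowski inequality with exponent $3/4$ and Lemma \ref{TwoPoint} give
\[
	\Bigl(\frac12\sum_\pm T_{I_\pm}^{3/4}\Bigr)^{4/3}\ge\bigl(u_I^p-4q_I(u)\bigr)D_I^2+A_I+4q_I(u)D_I^2=T_I .
\]
So $T^{3/4}$ is a submartingale. By Doob's inequality in $L^{4/3}$,
\[
	\int\max_{I\ni x}T_I\,dx\lesssim\int u^pD^2+\sum_Iq_I(u)D_I^2|I|\le\sum_K\rho_K(u)D_K^2|K| ,
\]
where the last step uses $D_I^2\le\frac12(D_{I_+}^2+D_{I_-}^2)$.

Now let $K\ne[0,1)$. If $u_K\ge u_{\widehat K}/2$, then $u_{\widehat K}^pD_K^2\le4T_K$. Otherwise $|u_K-u_{\widehat K}|\ge u_{\widehat K}/2$, and so $u_{\widehat K}^p\le4q_{\widehat K}(u)$. Therefore
\[
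	Z_{u,D}(x)^2\le4\max_{I\ni x}T_I+4\sum_{K\ni x}\rho_K(u)D_K^2 ,
\]
and the lemma follows by integration.
\end{proof}

We can now sum in $J$ for each $K$ separately. This is the only place in the proof of \eqref{error} where the hypothesis \eqref{light} is used.

\begin{lemma}\label{Summation}
For every $K\ne[0,1)$,
\[
	\sum_{J\text{ not a leaf}}\rho_K(f^J)\,\av{D^J}_K^2\,|J|\lesssim\frac1{p-1}\int_0^1\rho_K\bigl(f(\cdot,y)\bigr)\,dy .
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the family of intervals $J$ which are not leaves and satisfy $\av f_{\widehat K\times J}>0$. Only these intervals contribute to the sum, and every ancestor of a member of $\mathcal G$ is in $\mathcal G$. Put $n_J=\av{\nu^J}_K$. By \eqref{evolution} we have $n_{J_\pm}\ge n_J\pm\av{D^J}_K\ge0$, and hence
\begin{equation}\label{squares}
	\av{D^J}_K^2\,|J|\le n_{J_+}^2|J_+|+n_{J_-}^2|J_-|-n_J^2|J| .
\end{equation}
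If $J\in\mathcal G$, then \eqref{light} gives
\[
	n_{J_\pm}\le\av w_{K\times J_\pm}\le4\av w_{\widehat K\times J}\le4 .
\]
Sum \eqref{squares} over the $J\in\mathcal G$ contained in a given $J_0$. After cancellation, the positive terms that remain belong to pairwise disjoint halves of members of $\mathcal G$. Thus
\[
	\sum_{J\in\mathcal G,\ J\subseteq J_0}\av{D^J}_K^2\,|J|\le16\,|J_0| .
\]
Let $g(y)=\rho_K(f(\cdot,y))^{1/p}$. Since $\rho_K^{1/p}$ is convex, Jensen's inequality gives $\rho_K(f^J)\le\av g_J^p$. Now apply \eqref{CET}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{OneLevel}]
It remains to prove \eqref{error}. By Lemma \ref{Pairing} and the Cauchy--Schwarz inequality,
\[
	\mathcal E\lesssim\Bigl(\sum_J|J|\int V_{f^J,v^J}^2\Bigr)^{1/2}\Bigl(\sum_J|J|\int Z_{f^J,D^J}^2\Bigr)^{1/2},
\]
where $J$ runs over the intervals which are not leaves.

The convexity of $Q^{1/p}$ gives $V_{u,v}^2\le\bigl(M(Q(u,v)^{1/p})\bigr)^p$. We use Doob's inequality in $x$, and then \eqref{LP} in $y$:
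\[
	\sum_J|J|\int V_{f^J,v^J}^2\lesssim\frac1{p-1}\int_0^1\sum_Jq_J\bigl(f(x,\cdot)\bigr)|J|\,dx\lesssim\frac1{(p-1)^2}\int f^p .
\]
For the second factor we use Lemma \ref{Maximal}, Lemma \ref{Summation} and \eqref{rhosum}, in this order:
\begin{align*}
	\sum_J|J|\int Z_{f^J,D^J}^2
	&\lesssim\sum_K|K|\sum_J\rho_K(f^J)\av{D^J}_K^2|J|\\
	&\lesssim\frac1{p-1}\int_0^1\sum_K\rho_K\bigl(f(\cdot,y)\bigr)|K|\,dy\lesssim\frac1{(p-1)^2}\int f^p . \qedhere
\end{align*}
\end{proof}

\section{Passing to arbitrary weights}

We stay in the dyadic model for a moment. Let $w\ge0$ be any function on $[0,1)^2$ which does not vanish identically, and put $W=\cM_Nw>0$. For $0<\delta\le1$ write $\ell(\delta)=\log(e/\delta)$.

If $E\subseteq\{W\le2^j\}$, then the pair $\one_E$, $2^{-j}w$ satisfies \eqref{light}. Choose $p=1+1/\ell(\delta)$, as in Yano's extrapolation argument \cite{Yano}. Then $(t-\delta)_+\le\delta^{1-p}t^p\le e\,t^p$ for $t\ge0$, so Proposition \ref{OneLevel} gives
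\begin{equation}\label{onelevelset}
	\int(\cM_N\one_E-\delta)_+\,w\lesssim\ell(\delta)^2\,2^j|E|,\qquad E\subseteq\{W\le2^j\}.
\end{equation}
The next lemma adds up the levels of $W$ without loss.

\begin{lemma}\label{Levels}
For every set $F$ and every $0<\epsilon\le1$,
\[
	\int(\cM_N\one_F-\epsilon)_+\,w\lesssim\ell(\epsilon)^2\int_FW .
\]
\end{lemma}

\begin{proof}
Let $F_j=F\cap\{2^{j-1}<W\le2^j\}$, and write $F_{\ge k}$ and $F_{\le k}$ for the corresponding unions. Let $L$ be the smallest positive integer with $2^{-L}\le\epsilon^2$, and put $\delta=\epsilon/(3L)$. Then $\ell(\delta)\lesssim\ell(\epsilon)$. Define
\[
	U_k=\{\cM_N\one_{F_{\ge k}}>\epsilon/3\},\qquad E_k=U_k\cap F_{\le k-L}.
\]
The unweighted $L^2$ bound for $\cM_N$ gives $|E_k|\le|U_k|\lesssim\epsilon^{-2}|F_{\ge k}|$.

Suppose that $\av{\one_F}_R>\epsilon$, and let $k$ be the largest integer with $\av{\one_{F_{\ge k}}}_R>\epsilon/3$. Then $R\subseteq U_k$, and therefore
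\[
	\av{\one_F}_R\le\frac\epsilon3+\sum_{k-L<j\le k}\av{\one_{F_j}}_R+\av{\one_{E_k}}_R .
\]
Since $\epsilon/3+(L+1)\delta\le\epsilon$, it follows that
\[
	(\cM_N\one_F-\epsilon)_+\le\sum_j(\cM_N\one_{F_j}-\delta)_++\sum_k(\cM_N\one_{E_k}-\delta)_+ .
\]
By \eqref{onelevelset}, the integral of the right side against $w$ is at most a constant times
\[
	\ell(\epsilon)^2\Bigl(\sum_j2^j|F_j|+\sum_k2^{k-L}\epsilon^{-2}|F_{\ge k}|\Bigr)\lesssim\ell(\epsilon)^2\sum_j2^j|F_j|\lesssim\ell(\epsilon)^2\int_FW. \qedhere
\]
\end{proof}

For a general $f\ge0$, let $H_i=\{2^{i-1}<f\le2^i\}$ for $i\ge0$. Then $f\le\frac12+\sum_i2^i\one_{H_i}$, and $\sum_i2^i4^{-i-1}=\frac12$. Hence
\[
	(\cM_Nf-1)_+\le\sum_{i\ge0}2^i\bigl(\cM_N\one_{H_i}-4^{-i-1}\bigr)_+ .
\]
Apply Lemma \ref{Levels} to each term and rescale. We obtain
\begin{equation}\label{dyadicendpoint}
	\int(\cM_Nf-\lambda)_+\,w\lesssim\int\Phi_\lambda(f)\,\cM_Nw,\qquad\Phi_\lambda(t)=t\log^2\Bigl(e+\frac t\lambda\Bigr),
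\end{equation}
uniformly in $N$.

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Constants may now depend on $d_1$ and $d_2$. We may assume that $f$ is nonnegative and locally integrable. The averages $f_N$ and $w_N$ of $f$ and $w$ over products of leaves have the same maximal functions $\cM_N$ as $f$ and $w$. These maximal functions are constant on products of leaves, and $\Phi_\lambda$ is convex. So Jensen's inequality extends \eqref{dyadicendpoint} from $f_N,w_N$ to $f,w$.

Next take a dyadic grid of cubes in each factor $\R^{d_i}$. Halving a cube in one coordinate at a time refines the grid to a binary tree in which each set splits into two parts of equal measure. Each new set lies in a cube of the grid whose measure is at most $2^{d_i}$ times larger. Below a fixed cube, this tree is a copy of the tree of dyadic intervals. We apply \eqref{dyadicendpoint} on each product of two cubes of a fixed large size, and use monotone convergence. This gives
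\[
	\int(\cM'f-\lambda)_+\,w\le C\int\Phi_\lambda(f)\,\cM w
\]
for the maximal operator $\cM'$ over the product of the two grids.

Every cube in $\R^d$ lies in a cube of comparable size from one of $3^d$ fixed dyadic grids; see \cite{LN}. So $\cM f$ is at most a constant times a sum of $3^{d_1+d_2}$ functions of the form $\cM'f$, and the last inequality holds with $\cM$ in place of $\cM'$. Since
\[
	(\cM f-\lambda)_+\le\bigl(\cM(f\one_{\{f>\lambda/2\}})-\lambda/2\bigr)_+ ,
\]
we obtain \eqref{endpoint}.

Finally, $t^p=p(p-1)\int_0^\infty(t-\lambda)_+\lambda^{p-2}\,d\lambda$ for every $p>1$. Integrating \eqref{endpoint} in $\lambda$ gives \eqref{FS2} with
\[
	C_p=Cp(p-1)\int_0^2s^{p-2}\log^2(e+1/s)\,ds .
\]
For $p\le2$ the integral is at most $C(p-1)^{-3}$.
\end{proof}

The last two steps also apply to \eqref{dyadicendpoint}, so \eqref{FS2} holds with $\cM_N$ on both sides, uniformly in $N$.

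\begin{proof}[Proof of Corollary \ref{Shift}]
Let $\Gamma$ be the set of families $\{\gamma_R\}$ of nonnegative step functions such that $\gamma_R$ is supported in $R$ and $\sum_R\gamma_R\le1$. This is a compact convex set in a finite-dimensional space. For every $w\ge0$,
\[
	\int(\cM_Nf)^pw\le C_p\int f^p\,\cM_Nw=C_p\max_{\gamma\in\Gamma}\int w\sum_R\av{f^p\gamma_R}_R\one_R .
\]
By the minimax theorem, applied with $\int w=1$, a single $\gamma\in\Gamma$ works for all $w$. Hence $(\cM_Nf)^p\le C_p\sum_R\av{f^p\gamma_R}_R\one_R$ pointwise. Put $\alpha_R=\mu(R)^{-1}\int\gamma_R\,d\mu$, or $\alpha_R=0$ if $\mu(R)=0$. The packing condition follows from $\sum_R\gamma_R\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Square}]
We may assume that $f\ge0$. Put $\omega_R=Q(\av f_R,|R|^{-1/2}(f,h_R))$. We claim that
\begin{equation}\label{LP2}
	\sum_R\omega_R|R|\le C_p\int f^p .
\end{equation}
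For $p=2$ this is Bessel's inequality. For $p<2$ it suffices to work in the dyadic model. Let $|\delta|<1$ and write $(1\pm\delta)^{2-p}=a\pm b$. As in Lemma \ref{TwoPoint} we have $|b|\le|\delta|$, and the binomial series gives $\frac12\le a\le1-c_p\delta^2$ with $c_p>0$. Therefore, for $|t\pm\eta|\le1\pm\delta$,
\begin{align*}
	\frac12\sum_\pm Q(1\pm\delta,t\pm\eta)&=\frac{t^2}a+\frac{(a\eta-bt)^2}{a(a^2-b^2)}\\
	&\ge t^2+c_p\delta^2t^2+(a\eta-bt)^2\ge Q(1,t)+c_p'\eta^2 .
\end{align*}
The resulting inequality extends to $|\delta|=1$ by continuity. Rescale it and sum over $I$, for the pair of functions $f^J,v^J$. We get
\[
	\sum_I\omega_{I\times J}|I|\le C_p\int Q(f^J,v^J)\,dx,
\]
and \eqref{LP} in the variable $y$ proves \eqref{LP2}.

A rectangle with $\av w_R>t$ lies in $\{\cM w>t\}$. Applying \eqref{LP2} to $f\one_{\{\cM w>t\}}$ and integrating in $t$ gives $\sum_R\omega_R\int_Rw\le C_p\int f^p\cM w$. Since
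\[
	(Sf)^2\le(\cM f)^{2-p}\sum_R\omega_R\one_R,
\]
H\"older's inequality and \eqref{FS2} finish the proof.
\end{proof}

\section{Optimality}

We work in the plane. Let $w=1$ and $f=\one_{[0,1]^2}$. Then $\cM f(x,y)\ge1/(xy)$ for $x,y\ge1$, so $C_p\ge(p-1)^{-2}$ in \eqref{FS2}. Similarly, $f=\delta^{-2}\one_{[0,\delta]^2}$ has integral $1$ and
\[
	\int(\cM f-1)_+\ge\log^2(1/\delta)-1 .
\]
So the power of the logarithm in \eqref{endpoint} cannot be lowered.

For \eqref{A1}, let $w=K>1$ on $[0,1]^2$ and $w=1$ elsewhere, and take $f=\one_{[1,2]\times[0,1]}$. Then $[w]_{A_1}\le K$ and $\|f\|_{L^p(w)}=1$. Since $\cM f\ge1/2$ on $[0,1]^2$, we have $\|\cM f\|_{L^p(w)}\ge K^{1/p}/2$.

To compare $\cM w$ with the iterated weight, let $M_1$ and $M_2$ be the Hardy--Littlewood operators in the two variables, and let $w=\one_{\{|x-y|<\delta\}}$ with $\delta$ small. Near the point $(0,1)$ we have $\cM w\lesssim\delta$, while $M_1M_2w$ and $M_2M_1w$ are at least $c\,\delta\log(1/\delta)$.

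The bound with the iterated weight holds for any product of two trees of sets, with any product measure. Our proof, on the other hand, uses the fact that each interval carries half the measure of its parent. Some regularity of this kind is necessary.

\begin{proposition}
Let $1<p<\infty$. There is no constant for which \eqref{FS2} holds for the maximal operators of all products of two finite trees of sets, with arbitrary product measures.
\end{proposition}

\begin{proof}
By Carleson's example \cite{Carleson}, for every $K$ there are finitely many dyadic rectangles $R_j=I_j\times J_j\subseteq[0,1)^2$, with union $F$, such that
\[
	\sum_{R_j\subseteq R}|R_j|\le|R|\quad\text{for all dyadic }R,\qquad\sum_j|R_j|\ge K|F| .
\]
Choose $N$ so that all their sides belong to $\cD$. Enlarge $[0,1)$ by adding one atom $e_I$, of small mass $\epsilon$, for each $I\in\cD$. The sets
\[
	\widetilde I=I\cup\{e_{I'}:I'\subseteq I\},\qquad I\in\cD,
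\]
and the singletons $\{e_I\}$ form a tree. On the square of the enlarged space, let $w$ be the weight which has mass $|R_j|$ at the point $(e_{I_j},e_{J_j})$ and vanishes elsewhere.

The only products which meet $F$ are the sets $\widetilde I\times\widetilde J$, and the average of $w$ over each of them is at most $1$. So the maximal function of $w$ is at most $1$ on $F$. For small $\epsilon$, the maximal function of $\one_F$ is at least $1/2$ at each point $(e_{I_j},e_{J_j})$. With $f=\one_F$, the left side of \eqref{FS2} is thus at least $2^{-p}K|F|$, while the integral on the right is at most $|F|$.
\end{proof}

Two questions remain open. First, \eqref{endpoint} gives a weak-type inequality with $L\log^2L$, whereas for strong $A_\infty$ weights $L\log L$ suffices \cite{Mitsis}. We do not obtain this weak-type endpoint for arbitrary weights. Second, Lemma \ref{Pairing} uses the tree structure in the first variable, so the proof does not cover three or more parameters.

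\end{document}
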